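\documentclass[reqno]{amsart}
\usepackage{amssymb}

\begin{document}
\centerline{\LARGE \bf On Translative Coverings by Simplices}

\vspace{0.7cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\centerline{\parbox{11.5cm}{\noindent{\bf Abstract.} By averaging one pointwise inequality, this note shows that every covering of $\mathbb{E}^n$ by translates of a simplex has density at least $n^n/(n+1)^{n-1}>(n+1)/e$. In particular, it gives a short proof of the bound $1+2^{-3n-7}$ of Xue and Zong for lattice coverings. The only geometric fact used is the formula for the volume of a pyramid.}}

\vspace{1cm}
\section{Introduction}

\bigskip
The question of how well tetrahedra can fill space goes back to Aristotle, and its packing version is part of Hilbert's 18th problem (see \cite{laga12}). This note deals with the covering version, in all dimensions, for simplices which are translates of each other.

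Write $T_n$ for a regular $n$-dimensional simplex and $W_n$ for the unit cube centered at the origin of $\mathbb{E}^n$. Let $K$ be a convex body, and let $X$ be a set with finitely many points in each bounded region. If $K+X=\mathbb{E}^n$, the {\it density} of this covering is
$$\theta (K,X)=\liminf_{\ell\to\infty}\frac{|X\cap \ell W_n|\cdot {\rm vol}(K)}{\ell^n}.$$
For a lattice $\Lambda$ it equals ${\rm vol}(K)/\det (\Lambda )$. The infimum over all such $X$ is the {\it translative covering density} $\theta^t(K)$, and the infimum over lattices is the {\it lattice covering density} $\theta^l(K)$. Both are affine invariants of $K$, and
$$1\le \theta^t(K)\le \theta^l(K).$$

In the plane, F\'ary \cite{fary50} obtained $\theta^l(T_2)=3/2$ in 1950, and Januszewski \cite{janu10} obtained $\theta^t(T_2)=3/2$ sixty years later.

In $\mathbb{E}^3$, Fu, Xue and Zong \cite{fu23} deduced $\theta^l(T_3)\ge 25/18$ from work of Fiduccia, Forcade and Zito \cite{fidu98} on abelian Cayley digraphs. A recent preprint of Xue \cite{xue26} gives a computer-assisted proof of the exact value $\theta^l(T_3)=125/63$. For arbitrary translates, Li, Fu and Zhang \cite{li22} showed that $\theta^t(T_3)\ge 1+\sqrt{2}/1152$.

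In $n$ dimensions, the first nontrivial lower bound is the main theorem of Xue and Zong \cite[Theorem 2]{xue18}:
$$\theta^l(T_n)\ge 1+\frac{1}{2^{3n+7}},\qquad n\ge 3.\eqno(1)$$
Their proof distinguishes two cases according to the number of neighbors of a simplex. It uses Hadwiger's bound for that number, a formula for the volume of $\mu T_n-\nu T_n$, the Rogers--Shephard characterization of simplices, and an expression for the density in terms of multiplicities. Later, Fu, Xue and Zong \cite{fu23} proved $\theta^l(T_4)\ge 343/264$ and stated, without proof, that their method gives
$$\theta^l(T_n)\ge \frac{n}{n-1+\left(\frac{n-1}{2n-1}\right)^{n-1}}.\eqno(2)$$
The right-hand sides of (1) and (2) both tend to $1$ as $n$ grows.

This note proves the following result, using none of the tools above.

\medskip\noindent
{\bf Theorem 1.} {\it For every $n\ge 1$, we have}
$$\theta^l(T_n)\ge \theta^t(T_n)\ge \frac{n^n}{(n+1)^{n-1}}>\frac{n+1}{e}.$$

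\medskip
When $n\ge 3$ we have $(n+1)/e\ge 4/e>1+2^{-16}\ge 1+2^{-3n-7}$. Thus Theorem 1 contains (1).

\vspace{0.5cm}
\section{Pyramids over Simplices}

\bigskip
Identify $\mathbb{E}^n$ with the hyperplane
$$\left\{ {\bf x}=(x_0,x_1,\ldots ,x_n)\in\mathbb{R}^{n+1}:\ x_0+x_1+\cdots +x_n=0\right\},$$
and put
$$S=\left\{ {\bf x}\in\mathbb{E}^n:\ x_i\le 1\ \mbox{for all}\ i\right\}.$$
This is a regular $n$-dimensional simplex, with barycentric coordinates $(1-x_i)/(n+1)$. By affine invariance we may take
$$T_n=\frac{n}{n+1}\,S=\left\{ {\bf x}\in\mathbb{E}^n:\ x_i\le \frac{n}{n+1}\ \mbox{for all}\ i\right\}.$$

For ${\bf x}\in\mathbb{E}^n$, define
$$f({\bf x})=\max\left\{0,\ 1-\max_i x_i\right\}.$$
This function vanishes outside $S$, and the region under its graph is a pyramid of height one with base $S$. Indeed, $0\le f\le 1$, and for $0<t\le 1$ the set where $f\ge t$ is $(1-t)S$. Hence
$$\int_{\mathbb{E}^n}f({\bf x})\,d{\bf x}=\frac{{\rm vol}(S)}{n+1}=\frac{(n+1)^{n-1}}{n^n}\cdot {\rm vol}(T_n).\eqno(3)$$

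\vspace{0.5cm}
\section{Translative Coverings by Simplices}

\bigskip
Place a copy of the pyramid at each point of $X$. The following lemma says that, if $T_n+X$ is a covering, then the heights of these pyramids add up to at least one everywhere.

\medskip\noindent
{\bf Lemma 1.} {\it If $T_n+X=\mathbb{E}^n$, then every ${\bf y}\in\mathbb{E}^n$ satisfies}
$$\sum_{{\bf u}\in X}f({\bf y}-{\bf u})\ge 1.$$

\medskip\noindent
{\bf Proof.} Denote the sum by $w$; only finitely many of its terms are nonzero. Split $X$ into disjoint classes $X_0,X_1,\ldots ,X_n$ by putting ${\bf u}$ into $X_i$ when $y_i-u_i$ is the largest coordinate of ${\bf y}-{\bf u}$, with ties broken arbitrarily. Let $w_i$ be the contribution of $X_i$ to $w$. Since $f\ge 0$, for every ${\bf u}\in X_i$ we have
$$w_i\ge f({\bf y}-{\bf u})\ge 1-(y_i-u_i).\eqno(4)$$

Now consider the point ${\bf z}$ with coordinates
$$z_i=y_i+w_i-\frac{w}{n+1},\qquad i=0,1,\ldots ,n.$$
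They add up to zero, so ${\bf z}\in\mathbb{E}^n$, and therefore ${\bf z}\in T_n+{\bf u}$ for some ${\bf u}\in X$. If $X_i$ is the class of this ${\bf u}$, then (4) gives
$$\frac{n}{n+1}\ge z_i-u_i=(y_i-u_i)+w_i-\frac{w}{n+1}\ge 1-\frac{w}{n+1}.$$
That is, $w\ge 1$. \hfill{$\square$}

\medskip\noindent
{\bf Proof of Theorem 1.} Suppose that $T_n+X=\mathbb{E}^n$. Fix $d$ with $S\subseteq dW_n$, and let $\ell >d$. If ${\bf y}\in (\ell -d)W_n$ and $f({\bf y}-{\bf u})>0$, then ${\bf u}\in {\bf y}-S\subseteq \ell W_n$. So, integrating the inequality of Lemma 1 over $(\ell -d)W_n$ and applying (3), we get
$$(\ell -d)^n\le |X\cap \ell W_n|\int_{\mathbb{E}^n}f({\bf x})\,d{\bf x}=\frac{(n+1)^{n-1}}{n^n}\cdot |X\cap \ell W_n|\cdot {\rm vol}(T_n).$$
Dividing by $\ell^n$ and letting $\ell\to\infty$ yields
$$\theta (T_n,X)\ge \frac{n^n}{(n+1)^{n-1}}=\frac{n+1}{(1+1/n)^n}>\frac{n+1}{e},$$
as required. \hfill{$\square$}

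\medskip\noindent
{\bf Remark 1.} For $n=2,3,4$ the bound equals $4/3$, $27/16$ and $256/125$. It falls short of the exact values of $\theta^t(T_2)$ and $\theta^l(T_3)$ quoted above, but it improves the bound of \cite{li22} for $\theta^t(T_3)$, and it exceeds (2) for every $n\ge 3$. Its order of growth matches the Coxeter--Few--Rogers bound $(e^{-3/2}+o(1))n$ for balls \cite{coxe59}. Together with Rogers' bound $\theta^t(K)\le n\log n+n\log\log n+5n$ for $n\ge 3$ \cite{roge57}, it determines $\theta^t(T_n)$ up to a factor $O(\log n)$.

\medskip\noindent
{\bf Remark 2.} The ratio $n/(n+1)$ comes from an optimization. For a covering by $rS$ with $0<r<1$, the same proof gives $w\ge (n+1)(1-r)$, and hence the lower bound $(n+1)^2r^n(1-r)$ for the density. This is largest at $r=n/(n+1)$.

\medskip\noindent
{\bf Remark 3.} Several ideas in the proof have precedents. The point ${\bf z}$ is obtained by adding to ${\bf y}$ one displacement for each nearby simplex, in the spirit of Bang's solution of the plank problem \cite{bang51}. Improving a volume bound by averaging a local inequality is familiar from van Wee's work on covering codes \cite{wee88}. Finally, Fu, Xue and Zong \cite{fu23}, following the method of \cite{fidu98}, also integrate the smallest barycentric coordinate, which on $S$ is a multiple of $f$. They do so over one facet, in order to estimate the part of a simplex lying outside a lattice tile.

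\vspace{0.5cm}
\end{document}
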